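# The Lenard–Balescu approximation on the torus holds up to time $N^{1/3}$ and fails there

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N+1$ particles on the torus $\mathbb T^d$ at thermal equilibrium, which move without any noise according to
$$\dot x_j=v_j,\qquad \dot v_j=-\frac{\varepsilon}{N}\sum_{l\ne j}\nabla V(x_j-x_l).$$
Kinetic theory predicts that at times $t\gg1$ the velocity of a tagged particle diffuses with the Lenard–Balescu coefficient. This was justified in [M. Duerinckx and L. Saint-Raymond, Probab. Math. Phys., 2021] for $t=N^r$ with $r<1/4$, and longer times were left open. We determine how far the prediction extends. For smooth positive definite $V$, it holds for all $1\ll t\ll N^{1/3}$, in every dimension and at every temperature. At times of order $N^{1/3}$ it is false: at high temperature, as soon as $V$ contains a Fourier mode together with its second harmonic, an echo lowers the diffusion coefficient by an amount that does not vanish as $N\to\infty$.

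## 1 Introduction

The mean-field dynamics of classical particles with pair potential $V$ and coupling constant $\varepsilon>0$ is
$$\dot x_j=v_j,\qquad \dot v_j=-\frac{\varepsilon}{N}\sum_{l\neq j}\nabla V(x_j-x_l),\qquad j=0,\dots,N. \tag{1.1}$$
It is a basic model for plasmas and self-gravitating systems. As $N\to\infty$ it is described by the Vlasov equation [BH77], for which every spatially homogeneous state is stationary. Thermalisation is therefore a finite-$N$ effect, and it was computed formally by Lenard [Len60] and Balescu [Bal60]. For a tagged particle in a Maxwellian background, their theory gives the Fokker–Planck equation
$$\partial_t f=\frac1N\nabla_v\cdot\big(D(v)(\nabla_v f+vf)\big), \tag{1.2}$$
with the explicit matrix $D$ in (1.3) below.

The formal argument assumes that pair correlations settle in a time of order one and that higher correlations remain negligible. It thus predicts (1.2) at all times $1\ll t\lesssim N$. Its justification is a long-standing problem (see [Spo91] for background). The closest earlier result we know is that of Duerinckx and Saint-Raymond [DSR21], who derive the Lenard–Balescu correction near equilibrium on times $N^r$, $r<1/4$. Duerinckx and Le Bihan [DLB25] reach times of order $N$, but for a truncated hierarchy in high dimension rather than for (1.1).

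This paper finds the time up to which (1.2) gives the right rate of relaxation on the torus. The answer has two parts.

- In Theorem 1.2, we show that the prediction is correct whenever $1\ll t\ll N^{1/3}$.
- In Theorem 1.3, we show that it is incorrect at times of order $N^{1/3}$. Hence the result of [DSR21] cannot be extended to all $r<1$.

The mechanism behind the second statement is an echo [GOM67]. A pair correlation with wave vector $k$ is not destroyed by free transport. It only oscillates faster and faster in the velocities. After a time $t$, a third particle kicks both members of the pair at a rate of order $t^2/N$. The kick can turn $k$ into a vector pointing the opposite way, after which the oscillations unwind and the correlation reappears. The time scale $N^{1/3}$ is that of Dupree's resonance broadening [Dup66]. Correlated kicks have been discussed in the physics of plasma turbulence [Dup72], where they led to objections to quasilinear theory [ALP79]. We are not aware of a rigorous result of this kind for (1.1).

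Our method comes from the work of Cannizzaro, Erhard and Toninelli [CET23] on the anisotropic KPZ equation, which builds on [LQSY04] and was taken beyond weak coupling in [CMT25]. There, the generator is split into a part $\mathcal L_0$ that preserves the chaos decomposition and parts $\mathcal A_\pm$ that raise and lower the degree. An observable is then corrected by solving a truncated generator equation. The effective coefficient is read from $\mathcal A_-(\lambda-\mathcal L_0)^{-1}\mathcal A_+$, whose diagonal part dominates its off-diagonal part.

We follow the same plan, with two differences. First, here the diagonal part drops out, and the *off-diagonal* part survives and produces the echo. Second, (1.1) has no dissipation, so the Itô trick that controls the truncation error in [CET23] is unavailable. We replace it by a chain of $O(\log\log N)$ correctors whose memory shrinks doubly exponentially (Proposition 3.2). Shortening time intervals to control a Duhamel remainder goes back to [EY00].

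### 1.1 The model and the main results

Let $d\ge1$ and $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, with normalised Lebesgue measure. Let $M$ be the standard Gaussian density on $\mathbb R^d$, and set $z=(x,v)$ and $\mu(dz)=M(v)\,dx\,dv$. We start (1.1) from the Gibbs measure
$$\mathbb P\ \propto\ \exp\Big(-\frac{\varepsilon}{N}\sum_{j<l}V(x_j-x_l)\Big)\,\mu^{\otimes(N+1)},$$
which is invariant, and write $\mathbb E$ for the expectation. The temperature is one, since changing it amounts to changing $\varepsilon$. Particle $0$ is the tagged one.

**Definition 1.1.** The potential is *admissible* if $V(x)=\sum_{k\in\mathbb Z^d\setminus\{0\}}V_ke^{ik\cdot x}$ with $V_k=V_{-k}\geq0$ and $\sum_k|k|^mV_k\le e^{C(1+m)^2}$ for all $m$. A smooth $\varphi:\mathbb R^d\to\mathbb R$ is *admissible* if $\|\partial^\alpha\varphi\|_{L^2(M)}\le e^{C(1+|\alpha|)^2}$ for all $\alpha$.

This covers positive definite Gevrey potentials, and polynomial or compactly supported Gevrey test functions. The dielectric function and the Lenard–Balescu matrix are
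$$\mathfrak d_k(\zeta)=1+\varepsilon V_k\int_0^\infty|k|^2t\,e^{-\zeta t-|k|^2t^2/2}dt,\qquad D(v)=\pi\varepsilon^2\sum_{k}\frac{V_k^2\;k\otimes k}{|\mathfrak d_k(ik\cdot v)|^2}\int\delta\big(k\cdot(v-v')\big)M(v')\,dv'. \tag{1.3}$$

If the initial law is $g(v_0)\mathbb P$, the mean of $\varphi(v_0(t))$ is $\mathbb E[\varphi(v_0(t))g(v_0(0))]$. For $1\ll t_N\ll N$, equation (1.2) therefore predicts
$$\lim_{N\to\infty}\frac N{t_N}\,\mathbb E\Big[\big(\varphi(v_0(t_N))-\varphi(v_0(0))\big)\,g(v_0(0))\Big]=-\int\nabla\varphi\cdot D\nabla g\;M\,dv. \tag{1.4}$$

**Theorem 1.2.** *Let $\varepsilon>0$ and let $V,\varphi,g$ be admissible. If $t_N\to\infty$ and $t_N/N^{1/3}\to0$, then (1.4) holds.*

To state the main result, set $\bar D=\int\operatorname{tr}D\;M\,dv$ and
$$\Gamma=\frac{4\pi}{\sqrt3}\sum_{\substack{k,k'\in\mathbb Z^d\setminus\{0\}\\ k'\in\mathbb R_+k}}\frac{|k|^3|k'|^3}{|k+k'|^2}\,V_kV_{k'}V_{k+k'}^2 . \tag{1.5}$$
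Note that $\Gamma>0$ as soon as $V_kV_{2k}>0$ for one $k$.

**Theorem 1.3.** *Let $V$ be admissible. There are $C,\varepsilon_1>0$ such that, for all $\theta\in(0,1]$ and $\varepsilon\in(0,\varepsilon_1]$, with $T=(\theta N/\varepsilon^2)^{1/3}$,*
$$\limsup_{N\to\infty}\frac N{2T^2}\int_0^\infty e^{-t/T}\,\mathbb E|v_0(t)-v_0(0)|^2dt\ \le\ \bar D-\varepsilon^2\big(\Gamma\theta-C(\theta^{3/2}+\varepsilon)\big). \tag{1.6}$$
*If $\Gamma>0$, then for every sufficiently small fixed $\varepsilon>0$ there is $s>0$ such that, with $t_N=sN^{1/3}$,*
$$\liminf_{N\to\infty}\frac N{2t_N}\mathbb E|v_0(t_N)-v_0(0)|^2<\bar D. \tag{1.7}$$
*In particular, (1.4) fails at $t_N=sN^{1/3}$ for a linear function $\varphi$ and a polynomial $g\geq0$.*

**Remark 1.4 (Scope).** The two theorems identify the time at which (1.4) first fails. They say nothing about $t\gg N^{1/3}$. We see no reason for the deficit in (1.6) to disappear later, but we do not prove that it persists, and the limiting dynamics at times of order $N$ remains open. The effect needs exactly parallel wave vectors, so we make no claim about infinite-volume limits.

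### Organization of the article

Section 2 describes the action of the generator on the chaos decomposition. Section 3 contains the bound on truncation errors and the proof of Theorem 1.2. In Section 4 we solve the generator equation to third order, compute the off-diagonal term and prove Theorem 1.3. Appendix A collects the estimates on the linearised Vlasov flow.

### Notations and function spaces

Throughout, $N$ is large, $T\in[1,N]$ is a time scale, and
$$\lambda=1/T,\qquad u=\varepsilon/\sqrt N,\qquad\theta=u^2T^3,\qquad\text{with }\theta\le1 .$$
We write $e_k(x)=e^{ik\cdot x}$. The norm $\|\cdot\|$ without index is that of $L^2(\mathbb P)$, while $\langle\cdot,\cdot\rangle$ is the scalar product for $\mu$ or its tensor powers.

A *kernel of level $n$* is a function $f(z_0,z_1,\dots,z_n)$. Its slots $1,\dots,n$ are *background slots*. Let $E_l$ be integration of slot $l$ against $\mu$, and $P=\prod_{l\geq1}(1-E_l)$. The kernel is *centred* if $Pf=f$.

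Let $\mathcal H_m$ be the one-particle space with squared norm $\sum_{|a|+|b|\le m}T^{-2|b|}\|\partial_x^a\partial_v^bf\|^2_{L^2(\mu)}$, and let $\|f\|_m$ be the norm of $\mathcal H_m^{\otimes(n+1)}$. All our kernels have finite norm for every $m$. We also use
$$|f|_m=\sup_{l\ge1,\ k\ne0,\ p\in\{1,v^1,\dots,v^d\}}\big\|E_l\big(\overline{e_k}(x_l)\,p(v_l)f\big)\big\|_m ,$$
which measures what is left of $f$ after one background slot is absorbed.

A centred kernel of level $n\ge1$ is *fresh* if it does not depend on $v_n$. It then has the form $r=\sum_{k\ne0}g_k\otimes e_k$, and we set $[r]_m=\sum_k|k|^m\|g_k\|_m$.

We write $a\lesssim b$ if $a\le \exp(C(1+n+m)^C)\,b$, where $n$ and $m$ are the level and the regularity index involved. The constant $C$ may depend on $d,V,\varphi,\varepsilon$, but never on $N$ or $T$. It is independent of $\varepsilon$ for $\varepsilon\le\varepsilon_1:=(1+2\max_kV_k)^{-1}$. For example, $|f|_m\lesssim\|f\|_m$ and $\|\nabla_{v_i}f\|_m\lesssim T\|f\|_{m+1}$.

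## 2 Preliminaries

### 2.1 The chaos decomposition

For a kernel of level $n\le N$, set
$$S(f)=N^{-n/2}\sum_{j_1,\dots,j_n\in\{1,\dots,N\}\text{ distinct}}f(z_0,z_{j_1},\dots,z_{j_n}),$$
and extend $S$ linearly to sums of kernels of different levels. Since $S$ does not see permutations of the background slots, identities between kernels are understood up to such permutations.

For centred kernels of the same level, let $\langle f,g\rangle_F=\sum_\pi\langle f,g\circ\pi\rangle$, the sum being over those permutations. Different levels are declared orthogonal. Expanding the square gives, for sums of centred kernels,
$$\|S(f)\|_{L^2(\mu^{\otimes(N+1)})}\le\|f\|_F , \tag{2.1}$$
and $\|f\|_F^2\le n!\,\|f\|_0^2$ at level $n$.

**Lemma 2.1.** *The density of $\mathbb P$ with respect to $\mu^{\otimes(N+1)}$ is at most $e^{\varepsilon V(0)}$. Moreover, $|\mathbb E\,e_k(x_0-x_1)|\lesssim1/N$ uniformly in $k\neq0$.*

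*Proof.* Let $\rho_k=\sum_je_k(x_j)$. Then $2\sum_{j<l}V(x_j-x_l)=\sum_kV_k|\rho_k|^2-(N+1)V(0)\geq-2NV(0)$. The partition function is at least $1$ by Jensen's inequality, which gives the first claim. It follows that $\mathbb E|\rho_k|^2\lesssim N$. By exchangeability, $N(N+1)\,\mathbb E\,e_k(x_0-x_1)=\mathbb E|\rho_k|^2-(N+1)$. ∎

### 2.2 The linearised Vlasov flow

On one-particle functions, let $\mathcal L_0=v\cdot\nabla_x$ and
$$\mathcal Kf(z)=-\varepsilon\int\nabla V(x'-x)\cdot\nabla_vf(z')\,\mu(dz')=\sum_ki\varepsilon V_k\,\langle(k\cdot v)e_k,f\rangle\,e_k(x). \tag{2.2}$$
The bounded operator $\mathcal K$ accounts for screening. Let $U_0(t)=e^{t\mathcal L_0}$ and $U(t)=e^{t(\mathcal L_0+\mathcal K)}$. Both preserve each spatial Fourier mode and the mean.

The next lemma is a form of linear Landau damping, stated as smoothing estimates in the sense of Kato [Kat66]. It is proved in Appendix A.

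**Lemma 2.2.** *For $k\ne0$ there is a measure $\nu_k$ on $[0,\infty)$, of total variation $\lesssim1$ and with Laplace transform $1/\mathfrak d_k$, such that*
$$U(t)e_k=e_k\int_{[0,t]}e^{i(t-s)k\cdot v}\,\nu_k(ds). \tag{2.3}$$
*Uniformly in $k,k'\ne0$ and $p\in\{1,v^1,\dots,v^d\}$, the following bounds hold, and they also hold for $U_0$.*

1. *$\|U(t)f\|_m\lesssim(1+t/T)^m\|f\|_m$ for $t\geq0$.*
2. *$\big\|\int_0^\infty w(t)U(t)e_k\,dt\big\|_m\lesssim|k|^m\|(1+t/T)^mw\|_{L^2(\mathbb R_+)}$.*
3. *$\int_0^\infty|\langle pe_k,U(t)f\rangle|^2dt\lesssim\|f\|_0^2$.*
4. *$\int_0^\infty|\langle pe_k,U(t)e_{k'}\rangle|\,dt\lesssim1$.*

By expanding in an orthonormal basis, bounds 2 and 3 extend to $w$ and $f$ with values in any Hilbert space.

### 2.3 The action of the generator

Let $W_{il}=-\varepsilon\nabla V(x_i-x_l)\cdot\nabla_{v_i}$. The generator of (1.1) is
$$\mathcal L^N=\sum_jv_j\cdot\nabla_{x_j}+\frac1N\sum_{j\ne l}W_{jl},$$
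and it is skew-adjoint on $L^2(\mathbb P)$. The observables $S(f)$ lie in its domain, because multiplication by $v$ is controlled in $L^2(M)$ by one $v$-derivative.

On centred kernels of level $n$, let $\mathcal L_0$ be free transport in all slots, let $\mathcal K_l$ be $\mathcal K$ acting on slot $l$, and define
$$\mathcal L_1=\mathcal L_0+\sum_{l=1}^n\mathcal K_l,\qquad\mathcal A_+f=\frac{1}{\sqrt N}P\sum_{i=0}^nW_{i,n+1}f,\qquad\mathcal A_-f=\frac1{\sqrt N}P\sum_{l=1}^n\ \sum_{\substack{0\le i\le n\\ i\ne l}}E_lW_{il}f .$$
Thus $\mathcal A_\pm$ changes the level by $\pm1$.

The Gibbs measure is not a product measure. We compensate by Wick ordering with respect to the Debye correlation $h=-\sum_k\frac{\varepsilon V_k}{1+\varepsilon V_k}e_k$, and set
$$\mathcal Qf=\sum_{1\le i<l\le n}E_iE_l\big(h(x_i-x_l)f\big),\qquad I(f)=S(e^{-\mathcal Q}f).$$
The exponential is a finite sum, since $\mathcal Q$ lowers the level by two.

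The kernel $\mathcal A_+f$ is fresh, and so is $\mathcal K_lf$ once slot $l$ is moved to the end. Expanding $V$ and $h$ in Fourier series gives
$$[\mathcal A_+f]_m\lesssim uT\|f\|_{m+1},\qquad\|\mathcal A_-f\|_m\lesssim uT|f|_{m+1},\qquad[\mathcal K_lf]_m+\|\mathcal Qf\|_m\lesssim\varepsilon|f|_m. \tag{2.4}$$
Together with (2.1) and Lemma 2.1, this yields $\|I(f)\|\lesssim\|f\|_0$.

**Lemma 2.3.** *For a centred kernel $f$ of level $n<N$,*
$$\mathcal L^NI(f)=I\big((\mathcal L_1+\mathcal A_++\mathcal A_-)f\big)+\mathcal R(f),\qquad\|\mathcal R(f)\|\lesssim u(1+\varepsilon T)|f|_1+\frac{\varepsilon T}N\|f\|_1. \tag{2.5}$$

*Proof.* The force on a particle appearing in $S(f)$ comes either from a new particle or from one that already appears. Hence
$$\mathcal L^NS(f)=S(\mathcal L_0f)+N^{-1/2}\sum_{i=0}^nS(W_{i,n+1}f)+N^{-1}\sum_{\substack{0\le i,l\le n\\ i\ne l}}S(W_{il}f).$$
The kernel $W_{i,n+1}f$ is centred in every background slot except possibly $i$. The kernel $W_{il}f$ is centred except possibly in $i$ and $l$. In these slots we write $1=(1-E)+E$. We then use that removing a slot on which a kernel of level $n'$ does not depend produces the factor $(N-n'+1)/\sqrt N$.

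The first sum gives $S(\mathcal A_+f)+(1-n/N)\sum_lS(\mathcal K_lf)$. Up to factors $1+O(n/N)$, the second sum gives four kinds of terms:

- the terms $N^{-1}S(PW_{il}f)$, when no slot is averaged;
- $S(\mathcal A_-f)$, when only slot $l$ is averaged;
- the terms $N^{-1/2}S(PE_iW_{il}f)$, when only slot $i$ is averaged;
- $S(\mathcal Cf)$, where $\mathcal C=\sum_{i\ne l,\ i,l\geq1}E_iE_lW_{il}$, when both are averaged.

Gaussian integration by parts gives $E_iW_{il}f=-\varepsilon E_i(\nabla V(x_i-x_l)\cdot v_i\,f)$. So terms of the third kind have norm $\lesssim u|f|_0$. Terms of the first kind, and all the $O(n/N)$ corrections, have norm $\lesssim\varepsilon TN^{-1}\|f\|_1$. Therefore
$$\mathcal L^NS(f)=S\big((\mathcal L_1+\mathcal C+\mathcal A_++\mathcal A_-)f\big)+\text{error}, \tag{2.6}$$
with an error that obeys the bound in (2.5).

We next show that $\mathcal C=\mathcal L_1\mathcal Q-\mathcal Q\mathcal L_1$. It suffices to consider two slots carrying $e_kg_1\otimes e_{-k}g_2$ with $k\ne0$, where $g_1,g_2$ are functions of $v$. On other pairs of modes both sides vanish. Write $\langle g\rangle=\int gM$ and
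$$Z=i\big(\langle k\cdot v\,g_1\rangle\langle g_2\rangle-\langle g_1\rangle\langle k\cdot v\,g_2\rangle\big).$$
By (2.2), $\mathcal C$ gives $\varepsilon V_kZ$. On the other hand, $-\mathcal Q\mathcal L_1$ gives $\frac{\varepsilon V_k}{1+\varepsilon V_k}(1+\varepsilon V_k)Z$, which is the same. As $\mathcal C$ commutes with $\mathcal Q$, we obtain $(\mathcal L_1+\mathcal C)e^{-\mathcal Q}=e^{-\mathcal Q}\mathcal L_1$.

We now apply (2.6) to $e^{-\mathcal Q}f$. By (2.4), $\|(e^{-\mathcal Q}-1)f\|_m\lesssim\varepsilon|f|_m$, so the error in (2.6) still obeys (2.5). It remains to check that $S(\mathcal A_\pm e^{-\mathcal Q}f)$ and $I(\mathcal A_\pm f)$ both differ from $S(\mathcal A_\pm f)$ by $\lesssim\varepsilon uT|f|_1$.

Three of these four bounds follow directly from (2.4). The fourth requires $\|\mathcal Q\mathcal A_+f\|_0\lesssim\varepsilon uT|f|_1$. Consider the term $W_{i,n+1}f$ of $\mathcal A_+f$. If $\mathcal Q$ pairs the slots $i$ and $n+1$, the result vanishes, because $\int h\nabla V=0$ by parity. Any other pair contains a background slot of $f$ different from $i$. That slot is integrated against modes $e_k$ with $k\neq0$, which gives the factor $|f|_1$. ∎

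Since $uT^{3/2}=\theta^{1/2}$, the bounds (2.4) and (2.5) take a simple form in terms of
$$\mathsf n_m(f)=T^{-1/2}\|f\|_m+|f|_m .$$
Namely,
$$[\mathcal A_+f]_m+T^{1/2}\|\mathcal A_-f\|_m\lesssim\theta^{1/2}\,\mathsf n_{m+1}(f),\qquad T^{1/2}\|\mathcal R(f)\|\lesssim\theta^{1/2}\Big(\varepsilon+\frac1T+\sqrt{T/N}\Big)\mathsf n_1(f). \tag{2.7}$$

## 3 The effective diffusion coefficient

For $G\in L^2(\mathbb P)$, define
$$|||G|||=\lambda^{1/2}\|(\lambda-\mathcal L^N)^{-1}G\| .$$
We use two properties of this norm:
$$|||(\lambda-\mathcal L^N)G|||=\lambda^{1/2}\|G\|,\qquad|||G|||\le T^{1/2}\|G\|. \tag{3.1}$$

Identify $\varphi$ with the observable $\varphi(v_0)$, and let $\Delta_t\varphi=\varphi(v_0(t))-\varphi(v_0(0))$. If $\sigma$ is the spectral measure of $\mathcal L^N\varphi$, then
$$\mathbb E(\Delta_t\varphi)^2=\int\frac{2-2\cos\omega t}{\omega^2}\,\sigma(d\omega),\qquad|||\mathcal L^N\varphi|||^2=\int\frac{\lambda}{\lambda^2+\omega^2}\,\sigma(d\omega).$$
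Consequently,
$$|||\mathcal L^N\varphi|||^2=\frac{\lambda^2}2\int_0^\infty e^{-\lambda t}\,\mathbb E(\Delta_t\varphi)^2dt,\qquad\mathbb E(\Delta_T\varphi)^2\le CT\,|||\mathcal L^N\varphi|||^2. \tag{3.2}$$
Finally, we have the exact identity $\mathcal L^N\varphi=I(r)$, where
$$r=\mathcal A_+\varphi=-u\sum_kiV_k\;k\cdot\nabla\varphi(v_0)\,e_k(x_0-x_1),\qquad[r]_m\lesssim u. \tag{3.3}$$

### 3.1 Recursive estimates

For $0<\tau\le T$, let $R_\tau=(\tau^{-1}-\mathcal L_1)^{-1}=\int_0^\infty e^{-t/\tau}e^{t\mathcal L_1}dt$. This operator preserves centred kernels.

**Lemma 3.1.** *For fresh $r$ and centred $f$,*
$$\tau^{-1/2}\|R_\tau r\|_m+|R_\tau r|_m\lesssim[r]_m,\qquad\mathsf n_m(R_Tf)\lesssim T^{1/2}\|f\|_m .$$
*The same bounds hold with $\mathcal L_1$ replaced by $\mathcal L_0$.*

*Proof.* The group $e^{t\mathcal L_1}=U_0(t)\otimes U(t)^{\otimes n}$ has norm $\lesssim(1+t/T)^{m(n+1)}$ by Lemma 2.2(1). Such factors are absorbed by replacing $e^{-t/\tau}$ with $e^{-t/2\tau}$.

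It suffices to take $r=g\otimes e_k$, so that
$$R_\tau r=\int_0^\infty e^{-t/\tau}\,e^{t\mathcal L_1}g\otimes U(t)e_k\,dt .$$
Lemma 2.2(2) gives $\|R_\tau r\|_m^2\lesssim|k|^{2m}\|g\|_m^2\int_0^\infty e^{-t/\tau}dt$, which is the first bound.

For $|R_\tau r|_m$, suppose first that the last slot is absorbed. Then Lemma 2.2(4) gives a bound $\lesssim\|g\|_m$. If instead a slot $l$ of $g$ is absorbed, Lemma 2.2(2) and then 2.2(3) bound the squared norm by
$$|k|^{2m}\int_0^\infty\big\|E_l\big(\overline{e_{k'}}\,p\;U^{(l)}(t)g\big)\big\|_m^2\,dt\lesssim|k|^{2m}\|g\|_m^2,$$
where $U^{(l)}$ is $U$ acting on slot $l$.

For general $f$, the bound $\|R_Tf\|_m\lesssim T\|f\|_m$ is immediate. The bound $|R_Tf|_m\lesssim T^{1/2}\|f\|_m$ follows from the Cauchy–Schwarz inequality in $t$ and Lemma 2.2(3). ∎

For a fresh kernel, the second bound in (3.1) loses a factor $T^{1/2}$. The next proposition removes this loss entirely. It is what allows us to reach $T\asymp N^{1/3}$.

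**Proposition 3.2.** *Let $r$ be a fresh kernel of level at most $4$, with $[r]_m\lesssim a$ for all $m$. Then $|||I(r)|||\lesssim a$.*

*Proof.* Let first $r$ be fresh of any level $n<N$, and put $\chi=R_\tau r$. By Lemma 2.3,
$$I(r)=(\tau^{-1}-\mathcal L^N)I(\chi)+I(\mathcal A_+\chi)+I(\mathcal A_-\chi)+\mathcal R(\chi). \tag{3.4}$$
Write $\tau^{-1}=\lambda+(\tau^{-1}-\lambda)$. By (3.1) and Lemma 3.1, the first term has $|||\cdot|||$-norm at most
$$\tau^{-1}T^{1/2}\|I(\chi)\|\lesssim(T/\tau)^{1/2}[r]_0 .$$
By (3.1), (2.7) and Lemma 3.1, the last two terms have $|||\cdot|||$-norm $\lesssim[r]_1$. The kernel $\mathcal A_+\chi$ is fresh, and (2.4) gives $[\mathcal A_+\chi]_m\lesssim uT\tau^{1/2}[r]_{m+1}$. With $K=T/\tau\geq1$ and $\theta\le1$, we have shown
$$|||I(r)|||\le|||I(\mathcal A_+R_\tau r)|||+b,\qquad b\lesssim K^{1/2}[r]_1,\qquad[\mathcal A_+R_\tau r]_m\lesssim K^{-1/2}[r]_{m+1}. \tag{3.5}$$

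Now let $r_0$ be the kernel in the statement, and set
$$K_j=\exp\big((3/2)^j\big),\qquad r_{j+1}=\mathcal A_+R_{T/K_j}r_j .$$
We have $K_0\cdots K_{j-1}=e^{-2}K_j^2$. To bound $[r_j]_1$, we use the last estimate in (3.5) $j$ times, always with level and regularity index at most $j+5$. This gives
$$[r_j]_1\le e^{C(1+j)^C}K_j^{-1}a .$$

Let $J$ be the first index with $K_J\ge T$. Then $J=O(\log\log N)$, so all levels involved are smaller than $N$. At this step, (3.1) gives $|||I(r_J)|||\lesssim K_J^{1/2}[r_J]_0$. Summing (3.5) over $j<J$, we conclude that
$$|||I(r_0)|||\le a\sum_{j\ge0}e^{C(1+j)^C}K_j^{-1/2},$$
and the series converges. ∎

### 3.2 The diffusivity

**Proposition 3.3.** *Fix $\varepsilon>0$. Then $N|||\mathcal L^N\varphi|||^2\lesssim1$. If $T\to\infty$ and $\theta\to0$, then*
$$N|||\mathcal L^N\varphi|||^2\longrightarrow\mathcal E(\varphi):=\int\nabla\varphi\cdot D\nabla\varphi\;M\,dv .$$

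*Proof.* The first claim follows from (3.3) and Proposition 3.2.

For the second, apply (3.4) with $\tau=T$ and $r$ as in (3.3). Lemma 3.1 gives $\mathsf n_m(\chi)\lesssim u$. Hence (2.7), (3.1) and Proposition 3.2 yield
$$|||\mathcal L^N\varphi|||=\lambda^{1/2}\|I(\chi)\|+O(\theta^{1/2}u).$$
By (2.3), the corrector is
$$\chi=-u\sum_k\frac{iV_k\;k\cdot\nabla\varphi(v_0)\;e_k(x_0-x_1)}{\mathfrak d_k(\lambda-ik\cdot v_0)\,\big(\lambda-ik\cdot(v_0-v_1)\big)} .$$

Let $\bar\chi$ be the average of $\chi$ over $v_1$, and let $\chi^\perp=\chi-\bar\chi$. Applying Lemma 3.1 to each mode $k$ and summing gives $\|\bar\chi\|_0\lesssim u$. So $\lambda\|I(\bar\chi)\|^2=o(u^2)$.

Under $\mathbb P$, the velocities are independent of one another and of the positions. The summands of $I(\chi^\perp)$ are therefore orthogonal, and Lemma 2.1 gives
$$\|I(\chi^\perp)\|^2=\mathbb E|\chi^\perp(z_0,z_1)|^2=\|\chi^\perp\|_0^2+O(u^2T/N).$$
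It follows that $\lambda\|I(\chi)\|^2=\lambda\|\chi\|_0^2+o(u^2)$.

Finally, $\lambda/(\lambda^2+y^2)$ tends to $\pi\delta(y)$. The functions $1/\mathfrak d_k$ are uniformly bounded and continuous on the closed right half-plane, and $|\mathfrak d_k(-i\omega)|=|\mathfrak d_k(i\omega)|$. By dominated convergence, $N\lambda\|\chi\|_0^2\to\mathcal E(\varphi)$. ∎

*Proof of Theorem 1.2.* We pass from Laplace transforms to real time as in [CET23]. Let
$$y_N(s)=\frac N{t_N}\,\mathbb E(\Delta_{st_N}\varphi)^2 .$$
For $1\le t\le t_N$, (3.2) and Proposition 3.3 give $\mathbb E(\Delta_t\varphi)^2\lesssim t/N$. For $t\le1$, the same bound follows from $\|\mathcal L^N\varphi\|\lesssim u$. Thus $y_N(s)\lesssim s$ on $[0,1]$.

By stationarity, $|y_N(s)^{1/2}-y_N(s')^{1/2}|\le y_N(|s-s'|)^{1/2}$. The functions $y_N$ are therefore locally equicontinuous and bounded by $C(1+s)^2$.

Proposition 3.3 with $T=t_N/b$ shows that, for every $b>0$,
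$$\frac{b^2}2\int_0^\infty e^{-bs}y_N(s)\,ds\to\mathcal E(\varphi).$$
By uniqueness of the Laplace transform, every limit point of $y_N$ equals $s\mapsto2s\,\mathcal E(\varphi)$. In particular, $y_N(1)\to2\mathcal E(\varphi)$.

The map $(x_j,v_j)_j\mapsto(-x_j,v_j)_j$ preserves $\mathbb P$ and reverses time. So $\mathbb E[\varphi(v_0(t))g(v_0(0))]$ is symmetric in $\varphi$ and $g$, which gives
$$\mathbb E\big[\Delta_t\varphi\;g(v_0(0))\big]=-\tfrac12\,\mathbb E\big[\Delta_t\varphi\,\Delta_tg\big]. \tag{3.6}$$
Now (1.4) follows by polarisation. ∎

## 4 The truncated generator equation

### 4.1 Theorem 1.3: strategy of proof

In this section $\varepsilon\le\varepsilon_1$ and $\theta\in(0,1]$ are fixed, so that $T\to\infty$ and $T/N\to0$. The constants in $\lesssim$ and $O(\cdot)$ depend on neither $\varepsilon$ nor $\theta$, and $o(\cdot)$ refers to $N\to\infty$.

We take $\varphi(v)=v^a$, a coordinate of the velocity, and let $r=r^a$ be as in (3.3). We solve the generator equation approximately using levels $1$ to $3$, with an error of relative size $\theta^{3/2}+\varepsilon$. This is enough to see the term of order $\theta$.

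Screening has relative size $\varepsilon$, so we treat it as an error. We therefore work with the free resolvent $R=(\lambda-\mathcal L_0)^{-1}$ and define
$$\chi_1=Rr,\qquad\chi_2=R\mathcal A_+\chi_1,\qquad\chi_3=R\mathcal A_+\chi_2,\qquad\chi_1'=R\mathcal A_-\chi_2 .$$
The index is the level. These kernels are real and centred, and we set $\chi=\chi_1+\chi_1'+\chi_2+\chi_3$.

### 4.2 The approximate solution

**Proposition 4.1.** *With the notation above,*
$$|||\mathcal L^N\varphi|||^2\le\langle r,Rr\rangle+\langle r,R\mathcal A_-R\mathcal A_+Rr\rangle+Cu^2(\theta^{3/2}+\varepsilon)+o(u^2).$$

*Proof.* Lemma 3.1 and (2.7) give, for all $m$,
$$\mathsf n_m(\chi_1)\lesssim u,\qquad\mathsf n_m(\chi_2)\lesssim\theta^{1/2}u,\qquad\mathsf n_m(\chi_3)+\mathsf n_m(\chi_1')\lesssim\theta u. \tag{4.1}$$
By Lemma 2.3 and the definition of $\chi$,
$$\mathcal L^N\varphi-(\lambda-\mathcal L^N)I(\chi)=I\Big(\sum_l\mathcal K_l\chi+(\mathcal A_++\mathcal A_-)(\chi_3+\chi_1')+\mathcal A_-\chi_1\Big)+\mathcal R(\chi).$$
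We bound each term on the right in the norm $|||\cdot|||$.

- The kernels $\mathcal K_l\chi$ are sums of fresh kernels. By (2.4), (4.1) and Proposition 3.2, they contribute $O(\varepsilon u)$.
- The kernels $\mathcal A_+\chi_3$ and $\mathcal A_+\chi_1'$ are fresh. By (2.7), (4.1) and Proposition 3.2, they contribute $O(\theta^{3/2}u)$.
- By (3.1) and (2.7), $\mathcal A_-\chi_3$ and $\mathcal A_-\chi_1'$ contribute $O(\theta^{3/2}u)$, and $\mathcal R(\chi)$ contributes $O(\varepsilon u)+o(u)$.
- For the remaining term, we use the formula
$$\chi_1=-u\sum_kiV_kk^a\,e_k(x_0-x_1)\int_0^\infty e^{-\lambda t+itk\cdot(v_0-v_1)}dt. \tag{4.2}$$
In $\mathcal A_-\chi_1$, the derivative in $v_0$ produces a factor $tk$, and the average over $v_1$ produces $e^{-t^2|k|^2/2}$. Hence $\|\mathcal A_-\chi_1\|_0\lesssim u^2$, and the contribution is $O(T^{1/2}u^2)=o(u)$.

Moreover, Lemma 2.1, (2.1) and (2.4) give $\|I(\chi)\|\le\|\chi\|_F+O(\varepsilon uT^{1/2})$. Using (3.1) and (4.1), we obtain
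$$|||\mathcal L^N\varphi|||^2\le\lambda\|\chi_1\|_0^2+2\lambda\langle\chi_1,\chi_1'\rangle+\lambda\|\chi_2\|_F^2+Cu^2(\theta^{3/2}+\varepsilon)+o(u^2). \tag{4.3}$$

Since $\mathcal L_0$ is skew-adjoint, we have $2\lambda R^*R=R+R^*$. Therefore
$$\lambda\|\chi_1\|_0^2=\langle r,Rr\rangle,\qquad2\lambda\langle\chi_1,\chi_1'\rangle=\langle r,R\mathcal A_-\chi_2\rangle+\langle\chi_1,\mathcal A_-\chi_2\rangle,\qquad\lambda\|\chi_2\|_F^2=\langle\mathcal A_+\chi_1,\chi_2\rangle_F .$$
The adjoint of $W_{il}$ is $-W_{il}-\varepsilon\nabla V(x_i-x_l)\cdot v_i$. It follows that
$$\big|\langle\mathcal A_+\chi_1,\chi_2\rangle_F+\langle\chi_1,\mathcal A_-\chi_2\rangle\big|\lesssim u\,\big\|(|v_0|+|v_1|)\chi_1\big\|_0\,|\chi_2|_0 .$$
By (4.2), $\|(|v_0|+|v_1|)\chi_1\|_0\lesssim uT^{1/2}$. The right-hand side above is thus $O(u^3T^{1/2})=o(u^2)$. Inserting these identities in (4.3) completes the proof. ∎

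### 4.3 The off-diagonal term

**Proposition 4.2.** *With $\Gamma$ as in (1.5),*
$$\sum_{a=1}^d\langle r^a,R\mathcal A_-R\mathcal A_+Rr^a\rangle=-(\Gamma+o(1))\,u^4T^3=-(\Gamma\theta+o(1))\,u^2 .$$

*Proof.* We first note that the projections $P$ can be dropped. The one in $\mathcal A_-$ has no effect because $r^a$ is centred. The one in $\mathcal A_+$ subtracts a function that does not depend on $z_1$. The operator $\mathcal A_-$ either annihilates such a function or maps it to a function of $z_0$ alone, which is orthogonal to $R^*r^a$.

Write the three resolvents, from right to left, as integrals over $t_1,t_2,t_3\ge0$ with weight $e^{-\lambda(t_1+t_2+t_3)}$. On plane waves $\exp\big(i\sum_j(k_j\cdot x_j+\eta_j\cdot v_j)\big)$, the operators act as follows.

- Free transport for a time $t$ replaces $\eta_j$ by $\eta_j+tk_j$.
- $\mathcal A_+$ sums over a slot $i\in\{0,1\}$ and a mode $q\neq0$. It multiplies by $uV_q\,q\cdot\eta_i$, adds $q$ to $k_i$, and creates slot $2$ with $(k_2,\eta_2)=(-q,0)$.
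- $\mathcal A_-$ sums over $l\in\{1,2\}$ with $k_l\ne0$, and over $i'\ne l$. It multiplies by $uV_{k_l}(k_l\cdot\eta_{i'})e^{-|\eta_l|^2/2}$, adds $k_l$ to $k_{i'}$, and deletes slot $l$.

We start from the mode $(k_0,k_1)=(k,-k)$ of $r^a$, and denote the final momentum of slot $0$ by $-k'$. Only $k'\neq0$ contributes. The initial coefficient and the final scalar product, summed over $a$, give the factor
$$-u^2\,(k\cdot k')\,V_kV_{k'}\,e^{-(|\eta_0|^2+|\eta_*|^2)/2},$$
where $\eta_0$ and $\eta_*$ are the final frequencies of the two remaining slots.

*A uniform bound.* The final $\eta_0$ is affine in $t_3$ with slope $-k'\neq0$. The frequency $\eta_l$ is affine in $t_2$ with slope $k_l\ne0$. Hence the Gaussian factors make the integrals over $t_3$ and $t_2$ of order one. The two factors linear in $\eta$ are bounded by $(t_1+t_2)^2$ times a polynomial in $|k|+|q|$. So each term is at most $u^4T^3V_kV_q$ times such a polynomial, and we may take the limit term by term.

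*Terms of lower order.* Suppose that $\eta_l$ and the final $\eta_0$ vanish simultaneously on $[0,\infty)^3$ only at the origin. Then the term is $O(u^4)$, uniformly in $T$. We go through the cases.

- If $l=1$ and $i=0$, then $\eta_1=-k(t_1+t_2)$ vanishes only when $t_1=t_2=0$. Then $\eta_0=-k't_3$ forces $t_3=0$.
- If $l=1$ and $i=1$, then $\eta_1=0$ means $k(t_1+t_2)=qt_2$. The final $\eta_0$ equals $k(t_1+t_2+t_3)$ if $i'=2$. If $i'=0$, it equals $k(t_1+t_2)+qt_3=q(t_2+t_3)$. In both cases all three times vanish.
- If $l=2$, then $\eta_2=-qt_2$ forces $t_2=0$, and then $\eta_0=kt_1-k't_3$. There is a non-zero solution only if $k'\in\mathbb R_+k$. This excludes the diagonal terms $i=i'$, for which $k'=-k$.

*The echo.* We are left with $l=2$, $i\ne i'$ and $k'\in\mathbb R_+k$. If $(i,i')=(0,1)$, then $q=-(k+k')$. If $(i,i')=(1,0)$, then $q=k+k'$. Put $\alpha=|k|$ and $\beta=|k'|$, so that $|q|=\alpha+\beta$.

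In both cases, the factors from $\mathcal A_+$ and $\mathcal A_-$, apart from the Gaussian, multiply to
$$u^2V_q^2\,(q\cdot k)^2\,t_1(t_1+t_2).$$
The three frequencies in the Gaussians are parallel to $k$. Their lengths are $|y|$, $w$ and $|y-w|$, where
$$y=\alpha(t_1+t_2)-\beta t_3,\qquad w=(\alpha+\beta)t_2 .$$
Each of the two cases thus contributes $-u^4\alpha^3\beta(\alpha+\beta)^2V_kV_{k'}V_{k+k'}^2\,\mathcal J$, with
$$\mathcal J=\int_{[0,\infty)^3}t_1(t_1+t_2)\,e^{-\lambda(t_1+t_2+t_3)}\,e^{-(y^2+w^2+(y-w)^2)/2}\,dt_1dt_2dt_3 .$$

Change variables to $(s,y,w)$ with $s=t_1/T$. For fixed $(s,y,w)$, the quantity $\lambda(t_1+t_2+t_3)$ tends to $s(\alpha+\beta)/\beta$. Dominated convergence gives
$$\frac{\mathcal J}{T^3}\longrightarrow\frac1{\beta(\alpha+\beta)}\int_0^\infty s^2e^{-s(\alpha+\beta)/\beta}ds\int_0^\infty\!\!\int_{\mathbb R}e^{-(y^2+w^2-yw)}\,dy\,dw=\frac{2\pi}{\sqrt3}\,\frac{\beta^2}{(\alpha+\beta)^4}.$$
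Summing over the two cases and over $k,k'$ gives (1.5). ∎

### 4.4 Proof of Theorem 1.3

By (4.2),
$$u^{-2}\sum_a\langle r^a,Rr^a\rangle=\sum_k|k|^2V_k^2\int_0^\infty e^{-\lambda t-|k|^2t^2}dt\longrightarrow D_0:=\frac{\sqrt\pi}2\sum_k|k|V_k^2 .$$
We have $|\mathfrak d_k-1|\le\varepsilon V_k\le1/2$ on the imaginary axis, so (1.3) gives $\bar D=\varepsilon^2(D_0+O(\varepsilon))$. Propositions 4.1 and 4.2, together with (3.2) and $Nu^2=\varepsilon^2$, now give (1.6).

Suppose that $\Gamma>0$. Choose $\theta$ so that $C\theta^{3/2}\le\Gamma\theta/3$, and let $\varepsilon\le\varepsilon_1$ satisfy $C\varepsilon\le\Gamma\theta/3$. Then the right-hand side of (1.6) is strictly less than $\bar D$. Its left-hand side is the upper limit of
$$\int_0^\infty se^{-s}\;\frac N{2sT}\,\mathbb E|v_0(sT)-v_0(0)|^2\,ds .$$
Since $\int_0^\infty se^{-s}ds=1$, Fatou's lemma gives a value of $s$ for which the lower limit of the second factor is less than $\bar D$. As $T$ is a fixed multiple of $N^{1/3}$, this proves (1.7).

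By (3.6), the limit (1.4) then fails for $\varphi=g=v^a$ and some $a$. Since (1.4) is linear in $g$, it also fails for one of the two probability densities $g=(1\pm v^a)^2/2$ with respect to $M$. ∎

## Appendix A Some technical results on the linearised flow

*Proof of Lemma 2.2.* For $k\ne0$, the variable $k\cdot v$ has a uniformly bounded density under $M$, and also under $p^2M$. Plancherel's theorem therefore gives
$$\Big\|\int w(t)e^{itk\cdot v}dt\Big\|_{L^2(p^2M)}\lesssim\|w\|_{L^2}. \tag{A.1}$$
Each derivative $T^{-1}\partial_v$ brings down a factor of size at most $|k|t/T$, so (A.1) proves bound 2 for $U_0$. The dual of (A.1) is bound 3 for $U_0$. Bound 1 for $U_0$ follows from
$$T^{-1}\partial_vU_0(t)=U_0(t)\big(T^{-1}\partial_v+(t/T)\partial_x\big).$$
Bound 4 for $U_0$ follows from $|\langle pe_k,U_0(t)e_k\rangle|\le(1+|k|t)e^{-|k|^2t^2/2}$.

To treat $U$, write $\mathcal KU(t)f=\sum_kc_k(t)e_k$. Duhamel's formula reads
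$$U(t)f=U_0(t)f+\sum_k\int_0^tc_k(t-s)\,U_0(s)e_k\,ds. \tag{A.2}$$
Applying $\mathcal K$ gives the Volterra equation $c_k=c_k^0+G_k*c_k$, where
$$c_k^0(t)=i\varepsilon V_k\langle(k\cdot v)e_k,U_0(t)f\rangle,\qquad G_k(t)=-\varepsilon V_k|k|^2t\,e^{-|k|^2t^2/2}.$$
The Laplace transform of $G_k$ is $1-\mathfrak d_k$, and $\|G_k\|_{L^1}=\varepsilon V_k$.

If $\varepsilon V_k\le1/2$, the measure $\nu_k=\delta_0+G_k+G_k*G_k+\cdots$ has total variation at most $2$. For the finitely many other $k$, we use the Paley–Wiener theorem [GLS90, Chapter 2]. It states that if $G\in L^1(\mathbb R_+)$ and $1-\widehat G$ has no zero in $\{\operatorname{Re}\zeta\ge0\}$, then $1/(1-\widehat G)$ is the Laplace transform of $\delta_0$ plus an integrable function.

To check its hypothesis, note that
$$\operatorname{Im}\mathfrak d_k(i\omega)=-\varepsilon V_k\sqrt{\pi/2}\;\frac\omega{|k|}\,e^{-\omega^2/2|k|^2}.$$
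The curve $\omega\mapsto\mathfrak d_k(i\omega)$ thus meets the real axis only at $\mathfrak d_k(0)=1+\varepsilon V_k$ and at its limit $1$. By the argument principle, $\mathfrak d_k$ has no zero in the closed right half-plane.

In all cases $c_k=\nu_k*c_k^0$, and hence $\|c_k\|_{L^2}\lesssim\varepsilon|k|V_k\|f\|_0$ by bound 3 for $U_0$. Inserting this in (A.2) and using bound 2 for $U_0$ gives bound 1. Using instead bounds 3 and 4 for $U_0$, together with Young's inequality, gives bound 3.

For $f=e_k$ we have $c_k^0=G_k$, so that $\delta_0+c_k=\nu_k$, and (A.2) becomes (2.3). Bound 4 follows from (2.3) and Young's inequality. Finally,
$$\int_0^\infty w(t)U(t)e_k\,dt=\int_0^\infty\tilde w(t)U_0(t)e_k\,dt,\qquad\tilde w(t)=\int w(t+s)\,\nu_k(ds).$$
Minkowski's inequality gives $\|(1+t/T)^m\tilde w\|_{L^2}\lesssim\|(1+t/T)^mw\|_{L^2}$, which proves bound 2. ∎
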